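\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hG}{\widehat G}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{The multifractal spectrum of critical power-law\\ random band matrices with small bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random band matrices whose off-diagonal entries are Gaussian of size $b/|x-x'|$, a standard model of the critical point of the Anderson transition. The diagonal entries are assumed to have a Cauchy component, which may be arbitrarily small. We find the scaling exponents of the eigenvector moments $\sum_x|\psi(x)|^{2q}$ for all $q>0$, $q\ne1/2$, up to an error $o(b)$, with the size of the matrix sent to infinity first. They form the strongly multifractal spectrum that Mirlin and Evers derived from Levitov's renormalization group.
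\end{abstract}

\section{Introduction}
Let $H$ be a real symmetric or complex Hermitian $n\times n$ matrix indexed by the ring $\mathbb Z/n\mathbb Z$, and let $|x|$ be the distance from $x$ to $0$ on the ring. The entries are independent up to the symmetry. Off the diagonal they are centred Gaussians (circularly symmetric in the complex case) with
\begin{equation}\label{band}
\E|H_{xx'}|^2=\sigma^2(|x-x'|),\qquad \sigma(r)=\frac{b\,\varphi(r)}r,\qquad C_0^{-1}\le\varphi\le C_0,\quad |r\varphi'(r)|\le C_0 .
\end{equation}
The usual choices are $\sigma(r)=b/r$, $\sigma(r)=(1+r^2/b^2)^{-1/2}$ and $\sigma(r)=\pi b/(n\sin(\pi r/n))$, and $b$ is called the bandwidth. The diagonal entries are
\begin{equation}\label{diag}
H_{xx}=V_x=V_x'+\gamma\xi_x,\qquad\gamma>0,
\end{equation}
where the $\xi_x$ are standard Cauchy, the $V_x'$ are identically distributed with an arbitrary law (for example Gaussian, or zero), and all these variables are independent. The density $\rho$ of $V_x$ is positive, bounded, and satisfies $|\rho'|\le\rho/\gamma$.

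Denote by $E_k$ and $\psi_k$ the eigenvalues and normalized eigenvectors of $H$. We study the moments $P_q(\psi)=\sum_x|\psi(x)|^{2q}$, averaged over the eigenvectors at energy $E$:
\begin{equation}\label{Iq}
I_q(E)\,dE=\frac1n\,\E\sum_kP_q(\psi_k)\,\delta_{E_k}(dE),\qquad\langle P_q\rangle_E=\frac{I_q(E)}{I_1(E)} .
\end{equation}
Proposition \ref{p:repr} gives a version of the density $I_q$ which is defined at every $E$.

For band matrices with a rapidly decaying profile of width $W$, a change from localized to extended states at $W\sim\sqrt n$ was predicted in \cite{CMI,FM}. It was established for the second correlation function of characteristic polynomials in \cite{TSh14,SS17}, and \cite{TSh20} describes that function at the threshold. Delocalization above the threshold has since been proved in \cite{YY,ER}, localization below it in \cite{Dr}, and Poisson statistics in \cite{FZ}; see \cite{GR} for the critical window. This threshold is a finite-size crossover. A true Anderson critical point is expected to be distinguished by multifractal eigenvectors. As noted in \cite[Remark 1.2]{TSh20}, the characteristic polynomials studied there do not detect multifractality, and power-law band matrices are a natural place to find it.

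The ensemble with $\sigma(r)\sim br^{-\alpha}$ was introduced in \cite{MFDQS}. Its states are expected to be extended for $\alpha<1$, localized for $\alpha>1$, and critical for $\alpha=1$, which is our case. One writes $\langle P_q\rangle_E\approx n^{-\tau_q}$. The fractal dimension $D_q=\tau_q/(q-1)$, $q>1/2$, equals $1$ for extended states and $0$ for localized ones. Multifractality means that it depends on $q$ (see the review \cite{EM}). For small $b$, Levitov \cite{Lev} argued that an eigenvector spreads through rare resonances, which occur at a rate of order $b$ on every logarithmic scale. From this picture Mirlin and Evers \cite{ME} derived, for the real Gaussian ensemble at $E=0$,
\begin{equation}\label{ME}
\tau_q\approx\frac{4b}{\sqrt\pi}\,\frac{\Gamma(q-1/2)}{\Gamma(q-1)},\qquad q>1/2 .
\end{equation}
The exponents for $q<1/2$ are predicted by the symmetry $\tau_q=2q-1+\tau_{1-q}$ of \cite{MFME}.

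Formula (\ref{ME}) can be obtained by first-order perturbation theory when $b\log n\ll1$. It is a statement about a critical exponent only in the opposite regime, where an eigenvector takes part in an unbounded number of resonances. We know of no proof in that regime. The fractional moment method \cite{AM} gives localization for $\alpha>1$ and small $b$, but it stops short of $\alpha=1$. Localization lengths of power-law band matrices are studied in \cite{FYY}, and the hierarchical analogue is studied away from its critical point in \cite{vSW}.

The purpose of this paper is to prove the prediction for the ensemble (\ref{band})--(\ref{diag}). Put
\[
T(q)=\sqrt\pi\,\frac{\Gamma(q-1/2)}{\Gamma(q-1)},\qquad m=\begin{cases}\sqrt{2/\pi}&\text{in the real case},\\ \sqrt\pi/2&\text{in the complex case}.\end{cases}
\]
Thus $m$ is the mean modulus of a standard Gaussian variable.

\begin{theorem}\label{t:main}
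Fix $C_0$, the law (\ref{diag}), a compact set of energies, $\varkappa>0$, and $q>0$ with $q\neq1/2$. Let $\bar q=\max\{q,1-q\}$. There is $b_0>0$ such that for $0<b\le b_0$, all $n\ge2$, all $\varphi$ as in (\ref{band}) and all $E$ in the given set,
\[
\Big|\log\langle P_q\rangle_E-(\bar q-q)\log n+2m\rho(E)\,T(\bar q)\sum_{x\ne0}\sigma(|x|)\Big|\le\varkappa\,b\log n+C_b ,
\]
where $C_b$ does not depend on $n$, $\varphi$ or $E$.
\end{theorem}

For each of the three usual profiles, $\sum_{x\neq0}\sigma(|x|)=2b\log n+O(b)$. This gives

\begin{corollary}\label{c:main}
For these profiles, let $\tau_q$ be the upper or the lower limit of $-\log\langle P_q\rangle_E/\log n$ as $n\to\infty$ with $b$ fixed. Then, as $b\to0$,
\[
\tau_q=\begin{cases}4m\rho(E)\,T(q)\,b+o(b),&q>1/2,\\ 2q-1+4m\rho(E)\,T(1-q)\,b+o(b),&0<q<1/2 .\end{cases}
\]
\end{corollary}

\begin{remark}\rm
For real matrices and $\rho(E)=(2\pi)^{-1/2}$ the first line is (\ref{ME}). The second line is the symmetry of \cite{MFME}, up to $o(b)$. For $q>1/2$, $q\neq1$, we get
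\[
D_q=4\sqrt\pi\,m\rho(E)\,\frac{\Gamma(q-1/2)}{\Gamma(q)}\,b+o(b).
\]
The coefficient is positive and strictly decreasing in $q$, so the eigenvectors are multifractal. The theorem also covers a window around the transition. If $\sigma(r)=br^{-\alpha}$ with $\alpha=1+\kappa/\log n$, the terms linear in $b$ are multiplied by $(1-e^{-\kappa})/\kappa$.
\end{remark}

\begin{remark}\rm
The number $\gamma$ may be arbitrarily small, but $b_0$ depends on it. The purely Gaussian diagonal of \cite{MFDQS} is therefore not covered. We also do not treat $q=1/2$, and we do not prove that the upper and lower limits in Corollary \ref{c:main} coincide at fixed $b$.
\end{remark}

The proof follows the resonance picture of \cite{Lev,ME}. The tools are spectral averaging \cite{SW}, Lloyd's averaging over Cauchy variables \cite{Ll}, and fractional moments in the spirit of \cite{AM,AENSS}. The only external estimate that we need is Minami's, stated in (\ref{Minami}).

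In Section 2 we express $I_q$ through a solution of the eigenvalue equation and outline the argument. Section 3 contains bounds which hold uniformly in the part of the matrix already revealed. Theorem \ref{t:main} is proved in Section 4.

Constants $C,c>0$ may depend on $C_0$, $q$, the law (\ref{diag}) and the set of energies. Further dependence is shown by a subscript. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix, and $\|\cdot\|_1$ is the trace norm.

\section{Outline of the proof of Theorem \ref{t:main}}

Let $1_S$ be the coordinate projection on a set $S$ of sites, $H_S$ the restriction of $H$ to $S$, and $\chi_a=1_{\{|x|<a\}}$. For an integer $a\ge1$, let $G_a$ be the inverse of the restriction of $H-E$ to $\{0<|x|<a\}$, extended by zero. It exists almost surely. Put
\[
u_a=\delta_0-G_aH\delta_0,\qquad F_a=E+\langle H\delta_0,G_aH\delta_0\rangle,\qquad u=u_n,\quad F=F_n .
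\]
Thus $u(0)=1$ and $(H-E)u=0$ away from $0$. None of these objects depends on $V_0$.

\begin{proposition}\label{p:repr}
For $q>0$ we have $I_q(E)=\E\{\rho(F)\,\|u\|^{2-2q}\}$.
\end{proposition}
\pf Almost surely the matrix with the site $0$ removed has simple spectrum, and none of its eigenvectors is orthogonal to $H\delta_0$. Then the eigenvalues of $H$ are the solutions of $F(E)=V_0$, the eigenvectors are $u/\|u\|$, and $F'(E)=\|u\|^2$. By translation invariance, the measure in (\ref{Iq}) equals $\E\sum_k|\psi_k(0)|^{2q}\delta_{E_k}$. Integrate over $V_0$, and substitute $V_0=F(E)$ between consecutive poles of $F$. \qed

So we need the moments $\E\|u\|^{2s}$ for $s<1/2$. We reveal $H$ from the origin outwards. An integer $1\le a\le n/2$ is called a {\it cut}. Let $\mathcal F_a$ be generated by the entries $H_{xx'}$ with $|x|,|x'|<a$, and let $\E_a$, $\PP_a$ denote conditioning on $\mathcal F_a$. For $a<a'\le n$ put
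\begin{equation}\label{hG}
O=\{a\le|x|<a'\},\qquad B=1_OH\chi_a,\qquad\hG=1_OG_{a'}1_O=(H_O-E-BG_aB^*)^{-1}.
\end{equation}
The matrices $B$ and $H_O$ are independent of each other and of $\mathcal F_a$. Let $v_a$ stand either for $u_a$, or for $G_a\chi_L$ with a fixed $L\le a$. Schur's formula gives
\begin{equation}\label{Schur}
1_Ov_{a'}=-\hG Bv_a,\qquad\chi_av_{a'}-v_a=-G_aB^*1_Ov_{a'},\qquad F_{a'}-F_a=\langle Bu_a,\hG Bu_a\rangle .
\end{equation}

Sites near the cut are coupled to $O$ more strongly than the others. To account for this, for a vector or matrix $v$ whose rows $v(x)$ are indexed by $|x|<a$, we set
\[
d=d(x)=a-|x|,\qquad w_a(x)=\max\{1,a/(8d)\},\qquad\|v\|_a=\|w_a^{1/2}v\| .
\]
Since $|x-x'|\ge|x'|-|x|$, every $\mathcal F_a$-measurable $v$ satisfies, with $r=a'-a$,
\begin{equation}\label{flux}
\E_a\|Bv\|^2\le Cb^2\sum_{|x|<a}\|v(x)\|^2\frac r{d(d+r)}\le\frac{Cb^2}a\,\|v\|_a^2 .
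\end{equation}
The state at a cut is described by three numbers,
\[
z_a=\|u_a\|,\qquad y_a=\|u_a\|_a,\qquad R_a=\|G_a\|_a/a .
\]
We have $1\le z_a\le y_a$, and initially $z_1=y_1=1$, $R_1=0$.

Suppose that $O$ is a thin shell, that $R_a$ is moderate, and that $u_a$ has little mass near the cut. Then $Bu_a$ is close to $z_a\sigma(a)$ times a standard Gaussian vector. The new mass $1_Ou_{a'}$ is large only if one eigenvalue of $\hG^{-1}$ is close to $0$, and we find
\[
\PP_a\{\|1_Ou_{a'}\|>\tau z_a\}\approx\frac\mu\tau,\qquad\mu=2m\rho(E)\sum_{x\in O}\sigma(|x|).
\]
The old mass hardly changes. So $z_a^2$ is multiplied by $1+\tau^2$ at the rate $\mu\,d\tau/\tau^2$, and $\E z_a^{2s}$ is multiplied by about $1+\lambda(s)\mu$, where
\begin{equation}\label{lambda}
\lambda(s)=2s\int_0^\infty(1+\tau^2)^{s-1}d\tau=-T(1-s).
\end{equation}

There are three obstacles to iterating this.
\begin{enumerate}
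\item The coupling across a cut is not small, and resonances occur on all scales near it. Lemma \ref{l:layer} shows that $u_a$ carries little mass there.
\item The moments are dominated by events of polynomially small probability, on which Wegner's estimate says nothing about $R_a$. We therefore use only estimates which are conditional on $\mathcal F_a$, and show that long runs of large $R_a$ are very unlikely.
\item The norm $z_a$ is not monotone in $a$, which matters for $s<0$. We compare it with the monotone quantity $\|\chi_au\|$ and bound the number of scales on which the comparison fails.
\end{enumerate}

\section{Preliminary results}

In this section $p\in[1/2,1)$ is fixed, constants may depend on $p$, and $b$ is small. We often use the subadditivity of $X\mapsto X^p$, and the fact that $\PP\{X>t\}\le A/t$ for all $t>0$ implies $\E X^p\le CA^p$. We write $V_O$, $V'_O$ for the diagonal matrices with entries $V_x$, $V_x'$, $x\in O$.

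\begin{lemma}\label{l:apr}
Let $M$ be a fixed Hermitian matrix on a set $O$, and let $\hG=(M+V_O-E)^{-1}$. For fixed matrices $X,Y$ and $t>0$,
\begin{equation}\label{apr}
\PP\{\|X\hG Y\|>t\}\le C\|X\|\,\|Y\|/t .
\end{equation}
The mean spectral measure of $M+V_O$ at a vector $f$ has the density
\begin{equation}\label{Lloyd}
\omega\mapsto\pi^{-1}\,\E\,\im\langle f,(M+V'_O-\omega-i\gamma)^{-1}f\rangle\le\|f\|^2/(\pi\gamma).
\end{equation}
\end{lemma}
\pf If a function of $\xi_x$ is bounded and analytic in the lower half-plane, its mean is its value at $\xi_x=-i$. Applying this to the resolvent, one site at a time, gives (\ref{Lloyd}). Applying it to $\exp(i\tau\langle f,\hG f\rangle)$, $\tau>0$, shows that, given $V'$, the variable $\langle f,\hG f\rangle$ has a Cauchy law whose centre and width are at most $\|f\|^2/\gamma$ in modulus. By polarization, $\PP\{|\langle f,\hG f'\rangle|>t\}\le C\|f\|\|f'\|/t$.

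Let $g,g'$ be independent standard Gaussian vectors. By the Paley--Zygmund inequality, $|\langle g,Ag'\rangle|\ge c\|A\|$ with probability at least $c$, for any matrix $A$. Hence the left side of (\ref{apr}) is at most
\[
C\,\PP\{|\langle X^*g,\hG Yg'\rangle|>ct\}\le C\,\E\{\|X^*g\|\,\|Yg'\|\}/t\le C\|X\|\|Y\|/t .
\]
\qed

Minami's estimate \cite{Mi}, in the form given in \cite{CGK}, says the following. For any Hermitian $M$ and independent potentials with bounded density, the number $\mathcal N$ of eigenvalues of $M+V_O$ in an interval $I$ satisfies
\begin{equation}\label{Minami}
\E\,\mathcal N(\mathcal N-1)\le C(|O|\,|I|)^2 .
\end{equation}

\begin{lemma}\label{l:tail}
In the setting of Lemma \ref{l:apr}, let $k=|O|$ and let $g$ be an independent standard Gaussian vector. In the real case $M$ and $g$ are real. Then
\[
\Big|\PP\{\|\hG g\|>t\}-\frac{2m\rho(E)k}t\Big|\le C\Big(\frac kt\Big)^{6/5}+\frac{C\|M\|_1}t .
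\]
\end{lemma}
\pf We may assume that $\kappa=(k/t)^{1/5}\le1/2$. Let $\omega_i$ be the eigenvalues of $\hG^{-1}$. Then $\|\hG g\|^2=\sum\zeta_i^2$ with $\zeta_i=|g_i/\omega_i|$, where the $g_i$ are independent standard Gaussians, independent of the $\omega_i$. By (\ref{Lloyd}) and the resolvent identity, the intensity $\varrho$ of the $\omega_i$ satisfies
\[
\varrho+|\varrho'|\le Ck,\qquad|\varrho(0)-k\rho(E)|\le C\|M\|_1 .
\]
Let $N_t$ be the number of $\zeta_i$ larger than $t$. These bounds and (\ref{Minami}) give, for every $t$,
\[
\E N_t=\frac{2m\varrho(0)}t+O\Big(\frac k{t^2}\Big),\qquad\E N_t\le\frac{Ck}t,\qquad\E N_t(N_t-1)\le\frac{Ck^2}{t^2}.
\]
The lower bound follows from $\PP\{N_t\ge1\}\ge\E N_t-\E N_t(N_t-1)$.

For the upper bound let $t_1=\kappa^2t$. If $\sum\zeta_i^2>t^2$, then $N_{(1-\kappa)t}\ge1$, or $N_{t_1}\ge2$, or $\sum\zeta_i^21_{\zeta_i\le t_1}>\kappa t^2$. The first event has probability at most $2m\varrho(0)/t+C\kappa^6$, and the second at most $Ck^2/t_1^2=C\kappa^6$. The sum in the third has mean at most $Ckt_1$, so this event also has probability at most $C\kappa^6$. \qed

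\begin{lemma}\label{l:cut}
In the notation of (\ref{hG})--(\ref{Schur}), for $S\subset O$, $L'\le a$ and $t>0$,
\begin{align}
\PP_a\{\|1_Sv_{a'}\|>t\}&\le Cb\,(|S|/a)^{1/2}\,\|v_a\|_a/t,\label{new}\\
\PP_a\{\|\chi_{L'}(v_{a'}-v_a)\|>t\}&\le Cb^2a^{-1}\|G_a\chi_{L'}\|_a\,\|v_a\|_a/t\le Cb^2R_a\|v_a\|_a/t,\label{back}\\
\PP_a\{|F_{a'}-F_a|>t\}&\le Cb^2y_a^2/(at).\label{dF}
\end{align}
\end{lemma}
\pf Condition on everything except $V_O$ and apply (\ref{apr}) to (\ref{Schur}). Then average over $B$ by (\ref{flux}) and the Cauchy--Schwarz inequality. \qed

The next lemma controls the mass near a cut.

\begin{lemma}\label{l:layer}
Let $2L\le a\le n/2$. Let $v_k$, $L\le k\le a$, be one of the families $u_k$, $G_k\chi_L$, $G_k$, and let $Y^p=\max_k\E_L\|v_k\|^p$. Put $A=a$ for the third family and $A=0$ for the other two. Then
\[
\E_L\|(w_a-1)^{1/2}v_a\|^p\le C(bY+A)^p .
\]
\end{lemma}
\pf The number $Y$ is finite by Lemmas \ref{l:apr} and \ref{l:cut}. Let $O_{k,r}=\{k-r\le|x|<k\}$. Let $\mathcal K$ be the smallest number such that
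\begin{equation}\label{ansatz}
\E_L\|1_{O_{k,r}}v_k\|^p\le\mathcal K\Big(\frac r{k-L}\Big)^{3p/4}\qquad\text{for }L<k\le a,\quad1\le r\le\frac{k-L}2 .
\end{equation}
Fix such $k,r$, put $D=k-L$, and use the cut $k'=k-r$. Note that $D'=k'-L\ge D/2$. We have $1_{O_{k,r}}v_k=-\hG Bv_{k'}$, plus an extra term $\hG$ for the third family. By (\ref{apr}), $\E_{k'}\|\hG\|^p\le Cr^p\le Ca^p(r/D)^{3p/4}$. By (\ref{apr}) and (\ref{flux}), with $d=k'-|x|$,
\[
\E_{k'}\|\hG Bv_{k'}\|^p\le Cb^p\Big(\sum_x\|v_{k'}(x)\|^2\frac{r^2}{d(d+r)}\Big)^{p/2}.
\]
Split the sum into the layers $r'/2<d\le r'$, where $r'$ runs over the powers of $2$ up to $D'/2$, and the rest, where $d>D'/4$. Applying $\E_L$ and (\ref{ansatz}), we obtain the bound
\[
Cb^p\Big(\frac rD\Big)^pY^p+Cb^p\mathcal K\sum_{r'}\min\Big\{\sqrt{\frac r{r'}},\frac r{r'}\Big\}^p\Big(\frac{r'}{D'}\Big)^{3p/4}\le Cb^p(Y^p+\mathcal K)\Big(\frac rD\Big)^{3p/4}.
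\]
The sum is geometric on both sides of $r'=r$, because $1/2<3/4<1$. Thus $\mathcal K\le CA^p+Cb^p(Y^p+\mathcal K)$, and for small $b$ we get $\mathcal K\le C(bY+A)^p$.

Finally, $w_a-1$ vanishes for $a-|x|\ge a/8$, so
\[
\|(w_a-1)^{1/2}v_a\|\le\sum_r(a/r)^{1/2}\|1_{O_{a,r}}v_a\|,
\]
where $r$ runs over the powers of $2$ up to $a/4\le(a-L)/2$. Now apply (\ref{ansatz}). \qed

\begin{lemma}\label{l:growth}
Let $L$ be a cut and $2L\le a\le n/2$. Then
\begin{equation}\label{R}
\E_LR_a^p\le C(1+R_L^2L/a)^p,\qquad\E_L\|G_a\chi_L\|_a^p\le C\big(\sqrt{aL}\,(1+R_L^2)\big)^p .
\end{equation}
If $R_L\le1/b$, then also, for $L\le k\le n$,
\begin{equation}\label{grow}
\E_L\|u_k-u_L\|^p\le y_L^p\Big(\Big(\frac{2k}L\Big)^{Cb^p}-1\Big),\qquad\E_L\|(w_a-1)^{1/2}u_a\|^p\le Cb^py_L^p\Big(\frac{2a}L\Big)^{Cb^p}.
\end{equation}
The last bound applies in particular to $\E_L(y_a-z_a)^p$.
\end{lemma}
\pf For $L\le k\le a$, (\ref{new}) and (\ref{back}) at the cut $L$ give
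\[
\E_L\|G_k\chi_L\|^p\le C(LR_L+LR_L^2+\sqrt{aL}\,R_L)^p .
\]
Since $\|G_k\|\le2\|G_k\chi_L\|+\|\hG\|$, (\ref{apr}) then gives $\E_L\|G_k\|^p\le C(a+LR_L^2)^p$. Lemma \ref{l:layer} turns these two bounds into (\ref{R}).

Next let $\Delta_i=\max_{k\ge L}\E_L\|\chi_{2^iL}u_k-u_L\|^p$. By (\ref{back}), $\Delta_0\le Cb^py_L^p$. If $2^iL$ is a cut, then $\E_Ly_{2^iL}^p\le C(y_L^p+\Delta_i)$. This is clear for $i=0$ and follows from Lemma \ref{l:layer} for $i\ge1$. Applying (\ref{new}) at this cut, with $S\subset\{2^iL\le|x|<2^{i+1}L\}$, we get
\[
\Delta_{i+1}\le\Delta_i+Cb^p(y_L^p+\Delta_i).
\]
If $2^iL>n/2$, then $\Delta_{i+1}=\Delta_i$. Hence $y_L^p+\Delta_i\le y_L^p(1+Cb^p)^{i+1}$, which proves the first bound of (\ref{grow}). The second follows from it and Lemma \ref{l:layer}. \qed

\section{Proof of Theorem \ref{t:main}}

By (\ref{dF}) at the cut $a=1$, we have $c\le I_1(E)\le C$. So it suffices to estimate $I_q(E)$ for $q\ne1$. Put
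\[
s=1-\bar q<1/2,\qquad s_+=\max\{s,0\},\qquad\theta=(1-2s_+)/20,\qquad p=1-\theta/20 .
\]
Then $1-2s_+/p\ge19\theta$. We fix a small $\eps>0$, and then take $b$ sufficiently small depending on $\eps$. The symbol $o(\cdot)$ refers to $b\to0$ at fixed $\eps$ and is uniform in everything else. Let
\[
\ell=\lceil b^{\theta-1}\rceil,\qquad\delta=b\ell\sim b^\theta,\qquad\delta_1=b^p\ell\sim b^{19\theta/20},\qquad K=(1+\eps)^\ell .
\]
Note that $\delta_1^2$ and $b^{1/5}$ are $o(\delta)$, and that $K$ exceeds any fixed power of $1/b$.

Define radii by $a_0=1$, $a_{k+1}=a_k+\lceil\eps a_k\rceil$, and group them into blocks by $L_j=a_{j\ell}$. Then $K\le L_{j+1}/L_j\le K^3$. Let $J$ be the last index with $L_J\le n/2$, and redefine $L_{J+1}=n$. A block index in a subscript refers to the corresponding radius: $u_j=u_{L_j}$, $\E_j=\E_{L_j}$, and so on. We set $y_{J+1}=z_{J+1}=\|u\|$. For $j<J$ let
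\[
\mu_j=2m\rho(E)\sum_{L_j\le|x|<L_{j+1}}\sigma(|x|),\qquad\text{so that}\quad c\eps\delta\le\mu_j\le C\eps\delta .
\]
We call $j\le J$ {\it calm} if $R_j\le b^{-1/4}$, and {\it good} if in addition $y_j\le2z_j$. The index $0$ is good.

The central estimate concerns a single block. For $2\le t\le\infty$ put
\[
\Psi_t(x)=\min\{t,\max\{1,x\}\}^{2s},\qquad\lambda_t=2s\int_0^{\sqrt{t^2-1}}(1+\tau^2)^{s-1}d\tau,\qquad\lambda=\lambda_\infty=-T(\bar q).
\]

\begin{theorem}\label{t:key}
If $j<J$ is good, then
\[
\big|\E_j\Psi_t(z_{j+1}/z_j)-1-\lambda_t\mu_j\big|\le C\eps^{5/4}\delta .
\]
\end{theorem}

We first derive Theorem \ref{t:main} from this. Write
\[
\Sigma=\lambda\sum_{j<J}\mu_j,\qquad\mathcal E=\eps^{5/4}\delta J .
\]
Since $J\le2\log n/(\eps\ell)$, we have $\mathcal E\le2\eps^{1/4}b\log n$. Also $\Sigma$ differs from $-2m\rho(E)T(\bar q)\sum_{x\neq0}\sigma(|x|)$ by $O(1)$. As $\eps$ is arbitrary, it is enough to prove
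\begin{equation}\label{goal}
c_b\,e^{\Sigma-C\mathcal E}\le n^{q-\bar q}I_q(E)\le C_b\,e^{\Sigma+C\mathcal E}.
\end{equation}

\begin{lemma}\label{l:calm}
Let $j$ be calm.
\begin{enumerate}
\item[(i)] For $j<j+h\le J+1$ we have $y_{j+h}\le z_j+\Delta y_j$, where $\Delta\ge0$ and $\E_j\Delta^p\le e^{Ch\delta_1}-1$. Hence, for $0\le\alpha<p$ and any event $\mathcal A$,
\begin{equation}\label{Holder}
\E_j\{(y_{j+h}/y_j)^\alpha;\mathcal A\}\le e^{Ch\delta_1}\,\PP_j\{\mathcal A\}^{1-\alpha/p}.
\end{equation}
\item[(ii)] For $j+h\le J$ we have $\PP_j\{\text{none of }j+1,\dots,j+h\text{ is calm}\}\le b^{h/5}$.
\item[(iii)] If $j<J$ is good, then the event
\[
\mathcal R_j=\{j+1\text{ is calm},\ \ z_{j+1}\ge(1-b^{1/4})z_j,\ \ y_{j+1}-z_{j+1}\le b^{1/4}z_j\}
\]
has $\PP_j$-probability at least $1-Cb^{1/5}$. On this event $j+1$ is good.
\end{enumerate}
\end{lemma}
\pf Part (i) follows from (\ref{grow}) and H\"older's inequality.

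For (ii), let $\nu(R)$ be the least integer $\nu\ge1$ with $K^\nu\ge R^2$. Inspect the indices $j_0=j$, $j_{i+1}=j_i+\nu(R_{j_i})$, so that $j_1=j+1$. By (\ref{R}), $\E_{j_i}R^p_{j_{i+1}}\le C$ as long as $j_{i+1}\le J$. Therefore, for $h'\ge1$,
\[
\PP_{j_i}\{j_{i+1}\text{ is not calm},\ \nu(R_{j_{i+1}})\ge h'\}\le C\max\{b^{-1/4},K^{(h'-1)/2}\}^{-p}\le b^{0.24h'}.
\]
The inspected indices divide $\{j+1,\dots,j+h\}$ into consecutive intervals. There are $2^{h-1}$ such divisions. Each of them occurs, with all inspected indices not calm, with probability at most $b^{0.24h}$. This proves (ii).

Part (iii) follows from (ii), (\ref{back}) and the second bound of (\ref{grow}). \qed

By (\ref{Holder}) and the choice of $\theta$, if $j<J$ is good then
\begin{equation}\label{negl}
\PP_j\{\mathcal A\}\le Cb^{1/5}\quad\Longrightarrow\quad\E_j\{1+(y_{j+1}/z_j)^{2s_+};\mathcal A\}\le\delta^3 .
\end{equation}

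\subsection{The lower bound for $q>1/2$}

Let $\mathcal P_j$ be the event that, for all $i<j$,
\[
\mathcal R_i\text{ holds},\qquad z_{i+1}\le K^{1/10}z_i,\qquad|F_{i+1}-F_i|\le L_i^{-1/2}.
\]
On $\mathcal P_j$ the index $j$ is good, $z_j\le L_j^{1/10}$, and $|F_j-E|\le2$. By Lemma \ref{l:calm} and (\ref{dF}), on $\mathcal P_j$ the event $\mathcal P_{j+1}$ fails with conditional probability at most $Cb^{1/5}$. On $\mathcal P_{j+1}$ we have $(z_{j+1}/z_j)^{2s}\ge(1-Cb^{1/4})\Psi_\infty(z_{j+1}/z_j)$. So Theorem \ref{t:key} and (\ref{negl}) give, by induction,
\begin{equation}\label{low}
\E\{z_j^{2s};\mathcal P_j\}\ge\exp\Big(\lambda\sum_{i<j}\mu_i-C\mathcal E\Big),\qquad j\le J .
\end{equation}
This holds for every $s<1/2$. On $\mathcal P_J$, by (\ref{grow}) and (\ref{dF}), we have $\|u-u_J\|\le z_J/2$ and $|F-F_J|\le1$ with conditional probability at least $1/2$. For $q>1/2$ we have $s=1-q$, so Proposition \ref{p:repr} gives the lower bound in (\ref{goal}).

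\subsection{The upper bound for $1/2<q<1$}

Let $0<s<1/2$ and $\mathcal Y_j=\E y_j^{2s}$. For calm $j<J$,
\[
\E_j(y_{j+1}/y_j)^{2s}\le\exp(\lambda\mu_j+C\eps^{5/4}\delta).
\]
If $j$ is good, this follows from Theorem \ref{t:key}, Lemma \ref{l:calm}(iii) and (\ref{negl}). If it is not, then $y_{j+1}/y_j\le1/2+\Delta$, so the left side is at most $2^{-2s}+o(1)\le1$.

Now decompose $\mathcal Y_j$ according to the last calm index $j-h$ before $j$. For $h\ge2$ use (\ref{Holder}) and Lemma \ref{l:calm}(ii). This gives
\[
\mathcal Y_j\le\exp(\lambda\mu_{j-1}+C\eps^{5/4}\delta)\,\mathcal Y_{j-1}+\sum_{h=2}^j\delta^{2(h-1)}\mathcal Y_{j-h},\qquad1\le j\le J .
\]
For $j=J+1$ the same holds with the exponential replaced by $2$. Since $\lambda>0$ and $\delta^2=o(\delta)$, induction yields
\begin{equation}\label{up}
\E y_j^{2s}\le Ce^{\Sigma+C\mathcal E},\qquad j\le J+1 .
\end{equation}
The density $\rho$ is bounded, so the case $j=J+1$ is the upper bound in (\ref{goal}).

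\subsection{The upper bound for $q>1$}

Now $s<0$. Call a good index $j$ {\it stable} if $\|\chi_{L_j}u-u_j\|\le b^{1/2}z_j$. Let $N_1$ be the number of good indices $j\le J$ which are not stable. Let $N_2$ be the number of indices $j<J$ which are not good.

\begin{lemma}\label{l:count}
We have $\E\,b^{-N_1/2}\le\exp(Cb^{1/2}(J+1))$ and $\E\,2^{N_2/2}\le\exp(C\delta_1J)$.
\end{lemma}
\pf For $j\le k\le J$ let
\[
\mathcal A_{jk}=\{j\text{ is good},\ \ \|\chi_{L_j}(u_{k+1}-u_k)\|>2^{j-k-1}b^{1/2}z_j\}.
\]
This event is determined at the radius $L_{k+1}$. By (\ref{back}), $\PP_j\{\mathcal A_{jj}\}\le Cb$. For $h=k-j\ge1$, apply (\ref{back}) at the cut $L_k$ together with $\min\{1,X\}\le X^{p/2}$. The Cauchy--Schwarz inequality, (\ref{R}) and Lemma \ref{l:calm}(i) then give, for good $j$,
\[
\PP_j\{\mathcal A_{jk}\}\le C\,\E_j\Big(2^hb^{3/2}\,\frac{\|G_{L_k}\chi_{L_j}\|_{L_k}}{L_k}\,\frac{y_k}{z_j}\Big)^{p/2}\le C(2^hK^{-h/2})^{p/2}e^{Ch\delta_1}\le b^{h+1}.
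\]
If $j$ is good but not stable, then $\mathcal A_{jk}$ holds for some $k$. Take the first such $j$ and a corresponding $k$, then the first such index after $k$, and so on. We obtain disjoint intervals $[j_i,k_i]$ of total length at least $N_1$, for which all the events $\mathcal A_{j_ik_i}$ hold. Sum over all families of disjoint intervals, conditioning successively. This gives
\[
\E\,b^{-N_1/2}\le\Big(1+\sum_{h\ge1}(Cb^{1/2})^h\Big)^{J+1},
\]
which is the first bound.

For the second we use that $y_j$ is roughly halved at a calm index which is not good, while it can never fall below $1$. For calm $i<J$, let $i'$ be the next calm index, or $J$ if there is none. Let $\nu$ be the number of indices in $[i,i')$ which are not good, and put $\Theta_i=(2^\nu y_{i'}/y_i)^{1/2}$. If $i'=i+1$, then Lemma \ref{l:calm}(i) gives $\Theta_i\le(1+2\Delta)^{1/2}\le1+2\Delta^p$, whether or not $i$ is good. For $h\ge2$, (\ref{Holder}) and Lemma \ref{l:calm}(ii) give
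\[
\E_i\{\Theta_i;\,i'=i+h\}\le2^{h/2}e^{Ch\delta_1}b^{(h-1)/11}\le\delta^{h-1}.
\]
Hence $\E_i\Theta_i\le1+C\delta_1$. The product of the $\Theta_i$ over the successive calm indices has at most $J$ factors, and it equals $(2^{N_2}y_J)^{1/2}\ge2^{N_2/2}$. \qed

Take $t=1/\eps$, so that $|\lambda_t-\lambda|\le C\eps$. For $j<J$ put $X_j=\min\{t,\max\{1,z_{j+1}/z_j\}\}$ if both $j$ and $j+1$ are good, and $X_j=1$ otherwise. By Theorem \ref{t:key} and Lemma \ref{l:calm}(iii),
\begin{equation}\label{mart}
\E\prod_{j<J}X_j^{2s}\exp(-\lambda_t\mu_j1_{\{j\text{ is good}\}})\le e^{C\mathcal E}.
\end{equation}
The numbers $M_j=\|\chi_{L_j}u\|$ are nondecreasing, and $M_0=1$. If $j$ and $j+1$ are both stable, then $M_{j+1}/M_j\ge(1-2b^{1/2})X_j$. In all cases $M_{j+1}/M_j\ge1\ge X_j/t$. Therefore
\[
\|u\|\ge(1-2b^{1/2})^J\,t^{-2N_1}\prod_{j<J}X_j .
\]
On the event $\{N_1\le\eps^2\delta J,\ N_2\le\eps J\}$, it follows that $\|u\|^{2s}$ is at most $e^{\Sigma+C\mathcal E}$ times the product in (\ref{mart}). By Lemma \ref{l:count}, the complementary event has probability at most $Ce^{-A\delta J}$, for any fixed $A$, once $b$ is small. For large $A$ this is at most $Ce^\Sigma$. Since $\|u\|^{2s}\le1$ always, we conclude that $\E\|u\|^{2s}\le Ce^{\Sigma+C\mathcal E}$. This is the upper bound in (\ref{goal}).

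\subsection{The case $0<q<1/2$}

Now $s=q$, and (\ref{low}) and (\ref{up}) hold with this $s$.

\medskip\noindent{\it Upper bound.} Let $\widetilde G$ be the inverse of $H-E$ with $V_0$ replaced by $V_0'-i\gamma$. For $x\neq0$,
\[
\im\widetilde G_{xx}=\gamma|\widetilde G_{x0}|^2=\frac{\gamma\,|u(x)|^2}{(V_0'-F)^2+\gamma^2}.
\]
The mean of the right side over $V'_0$ is $\pi\rho(F)|u(x)|^2$. Also $\widetilde G_{xx}=(V_x-\zeta)^{-1}$, where $\zeta$ does not depend on $V_x$, so the mean of the left side over $V_x$ is at most $\pi\sup\rho$.

Let $X=\|(\chi_{L_{j+1}}-\chi_{L_j})u\|$, $j\le J$. We have just shown that $\E_j\{\rho(F)X^2\}\le C_bL_j$, and (\ref{new}) gives $\PP_j\{X>t\}\le C_by_j/t$. Splitting at $X=t:=L_j/y_j$, we get
\[
\E_j\{\rho(F)X^{2-2q}\}\le C_b(y_jt^{1-2q}+L_jt^{-2q})\le C_bL_j^{1-2q}y_j^{2q}.
\]
Sum over $j$, using the subadditivity of the power $1-q$ and (\ref{up}). This proves the upper bound in (\ref{goal}).

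\medskip\noindent{\it Lower bound.} Since $I_q\ge I_1\ge c$, we may assume that $n$ is large, depending on $b$. Let $a=L_{J-1}$ and $z=z_a$, and use (\ref{hG}) with $a'=n$. Note that $n\le C_ba$. By (\ref{low}) it suffices to prove that, on $\mathcal P_{J-1}$,
\begin{equation}\label{last}
\E_a\{\rho(F)\|1_Ou\|^{2-2q}\}\ge c_b\,n^{1-2q}z^{2q}.
\end{equation}

Theorem \ref{t:key} with $t=2$ shows that $z_J\ge(1+c\eps\delta)z$ with probability at least $c\eps\delta$, if $\eps$ is small. By Lemma \ref{l:calm}(iii) and (\ref{back}), outside an event of probability $Cb^{1/5}$ we have $\|u\|\ge(1-b^{1/4})z_J$ and $\|\chi_au\|\le(1+b^{1/4})z$. So $\|1_Ou\|\ge c_bz$ with probability at least $c_b$. Take $\eta=c'_b/n$ with $c_b'$ small. By (\ref{new}), (\ref{dF}) and (\ref{Lloyd}), with probability at least $c_b$ the following hold together:
\begin{equation}\label{event}
c_bz\le\|1_Ou\|\le C_bz,\qquad|F-F_a|\le C_bz^2/n,\qquad\hG^{-1}\text{ has no eigenvalue in }[-\eta,\eta].
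\end{equation}

Put $f=Bu_a$ and $\Phi(\omega)=F_a+\langle f,(\hG^{-1}-\omega)^{-1}f\rangle$. Then $\Phi(0)=F$ and $\Phi'(0)=\|1_Ou\|^2$. On the event (\ref{event}) we have $\im\Phi(i\eta)\ge c_bz^2/n$, and $|\Phi(i\eta)-F_a|\le C_bz^2/n\le1$ because $z\le n^{1/10}$.

Fix $v\in[F_a+2,F_a+3]$. Up to an additive real constant, $(v-\Phi)^{-1}$ is the Stieltjes transform of the measure $\nu_v$ which gives mass $1/\Phi'(\omega)$ to each solution of $\Phi(\omega)=v$. So on the event (\ref{event}),
\[
\int\frac{\eta\,\nu_v(d\omega)}{\omega^2+\eta^2}=\im\frac1{v-\Phi(i\eta)}\ge\frac{c_bz^2}n .
\]
By the rank-one formula, $(v-F_a)^2\nu_v$ is the spectral measure of $\hG^{-1}-ff^*/(v-F_a)$ at $f$. By (\ref{Lloyd}) and (\ref{flux}), the part $|\omega|>A\eta$ of the integral therefore has mean at most $C_bz^2/(An)$. Choosing $A=A_b$ large, we obtain
\begin{equation}\label{clark}
\PP_a\{\nu_v([-A\eta,A\eta])\ge c_bz^2/n^2\}\ge c_b .
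\end{equation}

Subtracting $\omega$ from all $V_x$, $x\in O$, turns $\Phi(0)$ and $\Phi'(0)$ into $\Phi(\omega)$ and $\Phi'(\omega)$. It changes the joint density of these potentials by a factor between $e^{-n|\omega|/\gamma}$ and $e^{n|\omega|/\gamma}$. Hence the left side of (\ref{last}) is at least
\[
c_bn\,\E_a\int_{-A\eta}^{A\eta}\rho(\Phi)\,(\Phi')^{1-q}d\omega=c_bn\int\rho(v)\,\E_a\sum_{|\omega|\le A\eta:\ \Phi(\omega)=v}\Phi'(\omega)^{-q}\,dv .
\]
The last sum is at least $\nu_v([-A\eta,A\eta])^q$. Since $|F_a-E|\le2$, we have $\rho(v)\ge c$ on $[F_a+2,F_a+3]$. So (\ref{clark}) gives (\ref{last}). This completes the derivation of Theorem \ref{t:main}.

\subsection{Proof of Theorem \ref{t:key}}

We begin with one thin shell. For a cut $a\ge1/\eps$ put $\bar a=\lceil\eps a\rceil$ and $\hat y_a=\|(1-\chi_{\bar a})u_a\|_a$. We call $a$ {\it regular} if $R_a\le b^{-1/2}$ and $\hat y_a\le\eps z_a$.

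\begin{lemma}\label{l:shell}
Let $a$ be regular, $a'=a+\bar a\le n/2$, and $O=\{a\le|x|<a'\}$. Fix $\tau_0\in(0,1)$. If $b$ is small enough, depending on $\eps$ and $\tau_0$, then for $\tau_0\le\tau\le1/\tau_0$,
\[
\Big|\tau\,\PP_a\{\|1_Ou_{a'}\|>\tau z_a\}-2m\rho(E)\sum_{x\in O}\sigma(|x|)\Big|\le C\eps^{5/4}b .
\]
\end{lemma}
\pf Write $z=z_a$ and $k=|O|\le4\eps a$. Regularity gives $y_a\le2z$. Let $\bar\sigma$ be the minimum of $\sigma(|x-x'|)$ over $x\in O$, $|x'|<\bar a$. By (\ref{band}), for such pairs $\sigma(|x-x'|)-\bar\sigma\le C\eps b/a$. In particular,
\begin{equation}\label{sbar}
k\bar\sigma=\sum_{x\in O}\sigma(|x|)+O(\eps^2b)\le C\eps b .
\end{equation}

The vector $Bu_a$ and the matrix $\hG$ are dependent, and we separate them as follows. Enlarging the probability space, write $B=\bar\sigma\Xi+B'$. Here $\Xi$ is a standard Gaussian matrix with rows in $O$ and columns in $\{|x'|<\bar a\}$, and $B'$ is an independent matrix with independent centred Gaussian entries. Put
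\[
e=\chi_{\bar a}u_a/\|\chi_{\bar a}u_a\|,\qquad g=\Xi e,\qquad B_0=B-\bar\sigma ge^* .
\]
Given $\mathcal F_a$, the vector $g$ is standard Gaussian and independent of $B_0$. Hence (\ref{flux}) also holds for $B_0$. Moreover $B_0u_a=B'u_a$, so
\begin{equation}\label{B0}
\E_a\|B_0u_a\|^2\le Ck\eps b^2z^2/a^2+Cb^2\hat y_a^2/a\le C\eps^2b^2z^2/a .
\end{equation}

Let $\phi=1_Ou_{a'}$ and $\phi'=\chi_au_{a'}$. They satisfy $(H_O-E)\phi+B\phi'=0$ and $\phi'=u_a-G_aB^*\phi$. Substitute $B=B_0+\bar\sigma ge^*$ and put $\hG_0=(H_O-E-B_0G_aB_0^*)^{-1}$. This gives
\begin{equation}\label{three}
\phi=-\bar\sigma\,\langle e,\phi'\rangle\,\hG_0g-\hG_0B_0u_a+\bar\sigma\,\langle g,\phi\rangle\,\hG_0B_0G_ae .
\end{equation}
Let $\kappa=\eps^{1/4}$. We estimate the terms on the right.
\begin{itemize}
\item By (\ref{back}), $\|\phi'-u_a\|\le\eps z$ outside an event of probability $Cb^{3/2}/\eps$. In that case $|\langle e,\phi'\rangle-z|\le2\eps z$.
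\item By (\ref{apr}) and (\ref{B0}), the second term has norm larger than $\kappa\tau z$ with probability at most $C\sqrt{k/a}\,\eps b/(\kappa\tau)\le C\eps^{5/4}b/\tau$.
\item The norm of the third term is $zX_1X_2$, where $X_1=\bar\sigma\|\hG_0B_0G_ae\|$ and $X_2=|\langle g,\hG Bu_a\rangle|/z$. By (\ref{apr}) and (\ref{flux}), $\PP_a\{X_1>t\}\le Cb^2R_a/t\le Cb^{3/2}/t$ and $\PP_a\{X_2>t\}\le Cb/t$. Hence $\PP_a\{X_1X_2>\kappa\tau\}\le Cb^{5/4}(\kappa\tau)^{-1/2}=o(b)$.
\end{itemize}
Up to an error $C\eps^{5/4}b/\tau$, the probability in the lemma therefore lies between the two numbers $\PP_a\{\bar\sigma\|\hG_0g\|>(1\pm C\kappa)\tau\}$.

We compute these by Lemma \ref{l:tail}, conditionally on $M=H_O-V_O-B_0G_aB_0^*$, which is independent of $g$ and $V_O$. We have
\[
\E_a\|M\|_1\le\sqrt k\,\E\|H_O-V_O\|+\E_a\{\|B_0\|\,\|B_0G_a\|\}\le Cbk+Cb^2R_aa\le Cba .
\]
So both numbers equal $2m\rho(E)k\bar\sigma(1+O(\kappa))/\tau+o(b)$. Together with (\ref{sbar}), this proves the lemma. \qed

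Now let $j<J$ be good, and write $L=L_j$, $z=z_j$, $\Psi=\Psi_t$. Until the end of the proof, $\E$ and $\PP$ are conditional on $\mathcal F_L$. Put $r_0=L$, and let $r_1<\dots<r_N=L_{j+1}$ be those radii $a_k$ which lie in $[4L/\eps,L_{j+1}]$. Then $N\le\ell$ and $r_1\le8L/\eps$. Define
\[
W_k=\frac{\|(1-\chi_{r_k})u_{r_{k+1}}\|}z,\qquad D_k=\frac{\|\chi_{r_k}u_{r_{k+1}}-u_{r_k}\|}z,\qquad Q_k=\Big(1+\sum_{i<k}W_i^2\Big)^{1/2}.
\]
The new pieces have disjoint supports, so
\begin{equation}\label{zQ}
|z_{r_k}/z-Q_k|\le\sum_{i<k}D_i .
\end{equation}
By (\ref{grow}), and by (\ref{new}) at the cut $\lceil\eps r_k\rceil\ge4L$, we have for $k\ge1$
\begin{equation}\label{m1}
\E\|u_{r_k}-u_L\|^p\le C\delta_1z^p,\qquad\E(y_{r_k}-z_{r_k})^p+\E\hat y_{r_k}^p\le C_\eps b^pz^p .
\end{equation}
Next, (\ref{new}) and (\ref{R}) give
\begin{equation}\label{m2}
\E_{r_k}W_k^p\le C_\eps b^p(y_{r_k}/z)^p,\qquad\E(Q_N-1)^p\le C_\eps\delta_1,\qquad\sum_{k<N}\E R_{r_k}^p\le C\ell+C_\eps b^{-1/2}\le C\ell .
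\end{equation}

\medskip\noindent{\it Step 1: the old mass does not move.} Let $D^*=\sum_{k<N}D_k1_{\{y_{r_k}\le3b^{-1/2}z\}}$. By (\ref{back}) and (\ref{m2}), $\E(D^*)^p\le C\ell b^{3p/2}$. Together with (\ref{m1}) and (\ref{m2}), this shows that outside an event of probability $Cb^{1/5}$,
\[
D^*\le b^{1/4},\qquad Q_N\le b^{-1/2},\qquad\max_k(y_{r_k}-z_{r_k})\le b^{-1/2}z .
\]
In that case (\ref{zQ}) and induction on $k$ show that $y_{r_k}\le3b^{-1/2}z$ for all $k$. Thus $\sum D_k=D^*\le b^{1/4}$. The function $\Psi$ is Lipschitz. On the exceptional event we use (\ref{negl}), and H\"older's inequality for $Q_N$. We obtain
\[
\E\Psi(z_{j+1}/z)=\E\Psi(Q_N)+o(\delta).
\]

\medskip\noindent{\it Step 2: irregular shells are negligible.} Let $\mathcal G_0$ be empty. For $1\le k<N$ let $\mathcal G_k$ be the event that $r_k$ is regular, $|z_{r_k}/z-1|\le\eps$, and $Q_k\le1+\eps$. It is $\mathcal F_{r_k}$-measurable. By (\ref{m1}), (\ref{m2}) and Markov's inequality,
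\begin{equation}\label{bad}
\sum_{k<N}\PP\{\mathcal G_k^c\}\le C_\eps\ell\delta_1 .
\end{equation}
By (\ref{m1}), $y_{r_k}/z\le2+\Delta_k$ with $\E\Delta_k^p\le C_\eps\delta_1$. So (\ref{m2}) and (\ref{bad}) give
\[
\sum_{k<N}\E\{W_k^p;\mathcal G_k^c\}\le C_\eps b^p\ell\delta_1=C_\eps\delta_1^2=o(\delta).
\]
Put $\widetilde Q_k=(1+\sum_{i<k}W_i^21_{\mathcal G_i})^{1/2}$. Since $2s_+<p$, we have $|\Psi(x)-\Psi(x')|\le C|x-x'|^p$ for all $x,x'\ge0$. Therefore
\[
\E\Psi(Q_N)=\E\Psi(\widetilde Q_N)+o(\delta).
\]

\medskip\noindent{\it Step 3: the main term.} Let $\mu^{(k)}=2m\rho(E)\sum_{r_k\le|x|<r_{k+1}}\sigma(|x|)$. Then $\mu^{(k)}\le C\eps b$ for $k\ge1$, and $\mu^{(0)}\le C_\eps b$. On $\mathcal G_k$ we have $1\le\widetilde Q_k\le1+\eps$ and
\[
\E_{r_k}\Psi(\widetilde Q_{k+1})-\Psi(\widetilde Q_k)=2s\int_0^{\sqrt{t^2-\widetilde Q_k^2}}(\widetilde Q_k^2+\tau^2)^{s-1}\,\tau\,\PP_{r_k}\{W_k>\tau\}\,d\tau .
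\]
Choose $\tau_0$ so that the integral of $(1+\tau^2)^{s-1}$ over $(0,\infty)\setminus[\tau_0,1/\tau_0]$ is at most $\eps^2$. By (\ref{new}), $\tau\,\PP_{r_k}\{W_k>\tau\}\le Cb$ for all $\tau$. By Lemma \ref{l:shell}, this quantity equals $\mu^{(k)}+O(\eps^{5/4}b)$ on $[\tau_0,1/\tau_0]$. So the increment equals $\lambda_t\mu^{(k)}+O(\eps^{5/4}b)$ on $\mathcal G_k$, and it vanishes off $\mathcal G_k$. Summing over $k$ and using (\ref{bad}), we get
\[
\E\Psi(\widetilde Q_N)=1+\lambda_t\mu_j+O(\eps^{5/4}\delta)+O(C_\eps\delta\delta_1).
\]
The last error is $o(\delta)$. Together with Steps 1 and 2, this proves Theorem \ref{t:key}. \qed

\end{document}
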